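\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\bj}{\mathbf j}
\newcommand{\cR}{\mathcal R}
\newcommand{\dm}{\,d\mathfrak m}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\title{Vortex lattices in the surface layer between $H_{C_2}$ and $H_{C_3}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Between the second and third critical fields, the surface layer of a three-dimensional superconductor is described by a Ginzburg-Landau problem in a half-space. This problem is one-dimensional when the field is parallel to the surface, and it is expected to produce a vortex lattice when the field is inclined. We prove this for small inclinations, at every field strength between the two critical fields. We obtain three terms in the expansion of the surface energy, and we show that the vortices of a ground state locally form a triangular lattice, stretched along the field by an explicit factor.
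\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A Type II superconductor in a strong magnetic field remains superconducting near its surface after the interior has become normal. For large Ginzburg-Landau parameter $\kappa$, this happens for applied fields $H=\kappa/\lambda$ with $\Theta_0<\lambda<1$, where $\Theta_0\approx0.59$ is the de Gennes constant. We fix such a $\lambda$ throughout.

In two dimensions the layer is described by the functional
\[
\mathcal F_{z,\lambda}(\phi)=\int_0^\infty|\phi'|^2+(t-z)^2|\phi|^2-\lambda|\phi|^2+\frac\lambda2|\phi|^4\,dt .
\]
Let $(\zeta,f)$, with $f>0$, minimize it over $z$ and $\phi$, and let $E_0$ be the minimum. Following a conjecture of Pan~\cite{Pan}, it was shown that $E_0$ is the energy per unit length of boundary. This was done by Almog and Helffer~\cite{AH} for $\lambda$ close to $\Theta_0$, by Fournais, Helffer and Persson~\cite{FHP} for $\lambda\le0.8$, and by Correggi and Rougerie~\cite{CR1} for all $\lambda<1$. In particular the two-dimensional layer is free of vortices~\cite{CR2}.

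In three dimensions the field meets the surface at an angle $\nu$, and the model problem is
\begin{equation}\label{eq:G}
\mathcal G(\psi)=\int|(\nabla-i\mathbf A)\psi|^2-\lambda|\psi|^2+\frac\lambda2|\psi|^4\,dx\,dt,\qquad (x,t)\in\R^2\times\R^+ .
\end{equation}
Here $\curl\mathbf A$ is a constant unit vector making the angle $\nu$ with the plane $t=0$. Minimize $\mathcal G$ on $(-\ell,\ell)^2\times\R^+$ among functions vanishing on the lateral boundary, and divide by $4\ell^2$. The limit as $\ell\to\infty$ exists and is denoted by $E(\lambda,\nu)$.

\begin{theorem}[\cite{FKP,FMP}]
Let $\Omega\subset\R^3$ be a smooth, bounded, simply connected sample in a constant field of strength $H=\kappa/\lambda$. Its Ginzburg-Landau ground state energy is
\[
\sqrt{\kappa H}\int_{\partial\Omega}E(\lambda,\nu(x))\,d\sigma(x)+o(\kappa),\qquad\text{as }\kappa\to\infty .
\]
Moreover $E(\lambda,0)=E_0$.
\end{theorem}

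For $\nu>0$ the quantity $E(\lambda,\nu)$ is known only as a limit. Kulik~\cite{Ku} predicted that the flux crossing the surface creates a lattice of vortices in the layer. Fournais, Miqueu and Pan~\cite{FMP} constructed formal solutions of lattice type, and proved that $E$ is monotone in $\nu$. As far as we know, no lattice structure has been established for ground states. Our aim is to do so for small $\nu$.

We use the following recent theorem, which is part of a conjecture of Cohn and Kumar~\cite{CK}. Let $\Lambda_\triangle$ be a triangular lattice with one point per unit area, and put
\[
\Theta(\tau)=\sum_{x\in\Lambda_\triangle\setminus\{0\}}e^{-|x|^2/4\tau}.
\]

\begin{theorem}[\cite{OAI}]\label{thm:UO}
Let $Y\subset\R^2$ be a periodic set with one point per unit area, and let $\tau>0$. The average over $a\in Y$ of $\sum_{a'\in Y\setminus\{a\}}e^{-|a-a'|^2/4\tau}$ is at least $\Theta(\tau)$.
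\end{theorem}

\subsection{Main results}
The layer has different stiffnesses across and along the field. They are
\begin{equation}\label{eq:s}
s_1=\min_{\eta}\int_0^\infty f^2\bigl(1+4(t-\zeta)\eta+\eta'^2\bigr)+2\lambda f^4\eta^2\,dt,\qquad s_2=\int_0^\infty f^2\,dt,
\end{equation}
where $\eta$ is real with $f\eta,f\eta'\in L^2$. We will see that $0<s_1<s_2$. Put
\[
s=\sqrt{s_1s_2},\qquad\alpha=(s_1/s_2)^{1/4}.
\]

It is convenient to normalize the tangential component of the field to one and to call the normal component $\beta$. Thus we take
\[
\mathbf A=\bigl(\mathcal A(x)-(t-\zeta)e_1,\,0\bigr),\qquad\mathcal A(x)=\tfrac\beta2x^\perp,\qquad R=\sqrt{2\pi/\beta}.
\]
One flux quantum crosses each area $R^2$ of the surface. Let $\Lambda\subset\R^2$ be a lattice whose cell has area $NR^2$, with $N\in\mathbb N$. We call $\psi$ $\Lambda$-periodic if each magnetic translation by a vector of $\Lambda$ multiplies $\psi$ by a constant of modulus one. Let $\mathsf E_\Lambda(\beta)$ be the least energy per unit area of such functions, and let $\mathsf E(\beta)=\inf_\Lambda\mathsf E_\Lambda(\beta)$.

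From now on we use \emph{stretched coordinates} on the surface, in which $x$ stands for the physical point $(\alpha x_1,x_2/\alpha)$. This preserves areas. Discs, distances and lattices always refer to these coordinates.

\begin{theorem}\label{thm:energy}
Let $\Theta_0<\lambda<1$. As $\nu\to0^+$,
\begin{equation}\label{eq:main}
E(\lambda,\nu)=E_0+\frac s2\,\nu\log\frac{2\pi}\nu+\frac{\gamma+sW_\triangle}{2\pi}\,\nu+o(\nu).
\end{equation}
Here $\gamma$ is the energy of a vortex core, and $W_\triangle$ is the renormalized Coulomb energy of the triangular lattice; see~\eqref{eq:gamma} and~\eqref{eq:W}. The same expansion, with $\beta$ in place of $\nu$, holds for $\mathsf E(\beta)$ and for $\mathsf E_{R\Lambda_\triangle}(\beta)$.
\end{theorem}

So a triangular lattice with one vortex per cell is optimal to this order. The next theorem shows that ground states on arbitrarily large cells choose this arrangement.

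\begin{theorem}\label{thm:lattice}
Let $\Theta_0<\lambda<1$ and $\beta\to0$. Let $\Lambda=\Lambda(\beta)$ have no non-zero vector shorter than $R/2$, and suppose that $\mathsf E_\Lambda(\beta)=\mathsf E(\beta)+o(\beta)$. Let $\psi$ be a $\Lambda$-periodic minimizer. Then there are a radius $\sigma=o(R)$ and a $\Lambda$-periodic set $Y$, with $(1+o(1))N$ points per cell, such that the following holds.
\begin{itemize}
\item[(i)] The discs $B_\sigma(a)$, $a\in Y$, are disjoint, and $\psi(\cdot,0)$ has winding number one on each $\partial B_\sigma(a)$.
\item[(ii)] Let $\varepsilon>0$. For all but $o(N)$ points $a\in Y$ per cell, there is a rotated copy $\Lambda'$ of $\Lambda_\triangle$ such that every point in $B_{1/\varepsilon}(0)$ of either of the sets $R^{-1}(Y-a)$ and $\Lambda'$ lies within $\varepsilon$ of the other set.
\end{itemize}
\end{theorem}

The hypothesis holds for all sufficiently large square cells, and $N$ is not assumed bounded. The vorticity not carried by $Y$ is negligible; see Proposition~\ref{prop:select}. In physical coordinates the lattice is elongated along the field, with aspect ratio $\sqrt{s_2/s_1}$.

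\begin{remark}
The results concern small angles only. We do not prove that minimizers are exactly periodic, and we do not determine the orientation of the lattice. Theorem~\ref{thm:UO} is needed only for the last term of~\eqref{eq:main} and for Theorem~\ref{thm:lattice}. Without it, the proof gives~\eqref{eq:main} with remainder $O(\nu)$.
\end{remark}

Several ideas in the proof come from earlier work. The energy identity~\eqref{eq:split} and the positivity of its right side are those of~\cite{CR1}. The separation into a core energy and a renormalized energy goes back to~\cite{BBH}. It was carried out for unboundedly many planar vortices by Sandier and Serfaty~\cite{SS}, whose theorem is the closest analogue of ours. It does not apply here, because the layer is three-dimensional, has a degenerate weight, and becomes an anisotropic planar medium only at long wavelengths. In place of a ball construction we use the decomposition of the Coulomb kernel into discs, due to Fefferman and de la Llave~\cite{FL}, together with the fact that the degree on a circle is an integer. The passage from Gaussian to Coulomb energies follows Petrache and Serfaty~\cite{PS}. For other recent work on triangular vortex lattices in the plane, see~\cite{DS,Rig}.

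Section~\ref{sec:1d} contains what we need about $f$. In Section~\ref{sec:3d} we relate the energy to a planar current and prove the upper bound. In Section~\ref{sec:vort} we locate the vortices and prove Theorems~\ref{thm:energy} and~\ref{thm:lattice}. Constants $c,C>0$ depend only on $\lambda$ unless otherwise stated.

\section{The one-dimensional problem}\label{sec:1d}

\subsection{Reminder for the profile}
By~\cite[Section~3]{FHP} we have $0<f\le1$ and
\begin{equation}\label{eq:f}
f''=\bigl((t-\zeta)^2-\lambda+\lambda f^2\bigr)f,\qquad f'(0)=0,\qquad\int_0^\infty(t-\zeta)f^2\,dt=0 .
\end{equation}
Moreover, for each $\varepsilon\in(0,1/2)$,
\begin{equation}\label{eq:gauss}
c_\varepsilon e^{-(\frac12+\varepsilon)(t-\zeta)^2}\le f(t)\le C_\varepsilon e^{-(\frac12-\varepsilon)(t-\zeta)^2}.
\end{equation}
By~\eqref{eq:f}, $|f'|$ obeys the same upper bound. Define
\[
\vartheta(t)=\frac2{f(t)^2}\int_t^\infty(t'-\zeta)f(t')^2\,dt',\qquad\omega=(1-\vartheta)f^2 .
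\]
Then $\vartheta(0)=0$ and $\vartheta\ge0$.

\subsection{A Hardy inequality}
\begin{lemma}
We have $\vartheta<1$. If $f\phi,f\phi'\in L^2(\R^+)$, then
\begin{equation}\label{eq:hardy}
\int_0^\infty f^2\Bigl|\phi-\int_0^1\phi\Bigr|^2dt\le C\int_0^\infty\omega|\phi'|^2\,dt .
\end{equation}
\end{lemma}

\begin{proof}
Let $b=f'/f+t-\zeta$. From~\eqref{eq:f},
\begin{equation}\label{eq:omega}
\omega'=2f^2b,\qquad\omega''=2f^2(b^2+1-\lambda+\lambda f^2)\ge2(1-\lambda)f^2 .
\end{equation}
Both $\omega$ and $\omega'$ tend to zero at infinity, so $b<0$ and $\omega>0$. Next,
\[
(f^2b^2)'=2f^2b\,\bigl((t-\zeta)b+1-\lambda+\lambda f^2\bigr),
\]
and the last factor is bounded above by some constant $C$. Hence $C\omega-f^2b^2$ decreases to zero, so $f^2b^2\le C\omega$. In particular $b$ is bounded. If $\phi(0)=0$, then
\[
2(1-\lambda)\int f^2|\phi|^2\le\int\omega''|\phi|^2=-4\Re\int f^2b\,\bar\phi\phi'\le C\Bigl(\int f^2|\phi|^2\int\omega|\phi'|^2\Bigr)^{1/2}.
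\]
Since $\omega\ge c$ on $[0,1]$, this implies~\eqref{eq:hardy}.
\end{proof}

\subsection{The stiffness}
An integration by parts turns~\eqref{eq:s} into
\[
s_1=\int f^2(1-\vartheta^2)\,dt+\min_\eta\int f^2(\eta'+\vartheta)^2+2\lambda f^4\eta^2\,dt .
\]
By~\eqref{eq:hardy} there is a unique minimizer $\eta_0$. It satisfies
\begin{equation}\label{eq:eta}
f^2(\eta_0'+\vartheta)(t)=-2\lambda\int_t^\infty f^4\eta_0\,dt',\qquad\eta_0'(0)=0 .
\end{equation}
Thus $s_1>0$. The choice $\eta=0$ gives $s_2$ and does not satisfy~\eqref{eq:eta}, so $s_1<s_2$. Put
\[
\eta=\eta_0/\alpha,\qquad m_1=\alpha^{-2}f^2(1+\vartheta\eta_0'),\qquad m_2=\alpha^2f^2 .
\]

\begin{lemma}\label{lem:m}
We have $|\eta'|\le C$, $|m_1|\le C\omega$, and $\int m_1\,dt=\int m_2\,dt=s$.
\end{lemma}

\begin{proof}
The right side of the first equation in~\eqref{eq:eta} is bounded by $C(\int_t^\infty f^6)^{1/2}$. By~\eqref{eq:omega}, $\omega(t)\ge c\int_t^\infty(t'-t)f^2\,dt'$. So~\eqref{eq:gauss} gives $f^2|\eta_0'+\vartheta|\le C\omega$. The two bounds follow, since $1+\vartheta\eta_0'=1-\vartheta^2+\vartheta(\eta_0'+\vartheta)$. Testing the equation for $\eta_0$ with $\eta_0$ gives $s_1=\int f^2(1+\vartheta\eta_0')$.
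\end{proof}

\section{Estimates on the three-dimensional problem}\label{sec:3d}

\subsection{Preliminaries}
If $\phi$ vanishes at $t=0$, then $\|(\nabla-i\mathbf A)\phi\|_2\ge\|\phi\|_2$. Since $\lambda<1$, the usual arguments (see~\cite{FH,FKP}) show that $\Lambda$-periodic minimizers exist, are smooth, and satisfy $|\psi|\le1$. Uniformly in $\Lambda$ and $\beta\le1$,
\begin{equation}\label{eq:decay}
|\psi|+|(\nabla-i\mathbf A)\psi|\le Ce^{-ct}.
\end{equation}
Indeed, apply the inequality above to $\chi(t)e^{-c|(x,t)-(x_0,t_0)|}\psi$, where $\chi$ is a cut-off vanishing at $t=0$, and use the equation and local elliptic estimates.

Write $\psi=fu$, $D=\nabla_x-i\mathcal A$ and $j(u)=\Im(\bar uDu)$. For $P\in\mathbb C^3$ let
\[
Q(P)=|P|^2-2\vartheta\Im(\bar P_1P_3)\ge(1-\vartheta)(|P_1|^2+|P_3|^2)+|P_2|^2 .
\]
For $\mathbb C^3\times\R$-valued functions of $t$ we use the Hilbert norm
\[
\|(P,z)\|^2=\int_0^\infty f^2Q(P)+\frac\lambda2f^4z^2\,dt .
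\]
At each point $x$, and for $\xi\in\R^2$, define
\begin{align*}
\Pi&=\bigl((\alpha^{-1}D_1u,\ \alpha D_2u,\ \partial_tu),\ |u|^2-1\bigr),&e&=\|\Pi\|^2,\\
\Pi_\xi&=\bigl((i\alpha^{-1}\xi_1u,\ i\alpha\xi_2u,\ \xi_1\eta'u),\ 2\xi_1\eta\bigr),&\cR_\xi&=\|\Pi-\Pi_\xi\|^2 .
\end{align*}
Thus $\cR_\xi$ measures the distance from a layer flowing with velocity $\xi$.

Let $\T=\R^2/\Lambda$. For periodic $\psi$ that decays exponentially together with its derivatives, we have on $\T\times\R^+$
\begin{equation}\label{eq:split}
\mathcal G(\psi)=E_0|\T|+\int_\T e\,dx .
\end{equation}
To see this, expand $\mathcal G(fu)$ and use~\eqref{eq:f}. The only term not already in~\eqref{eq:split} is $2\alpha^{-1}(t-\zeta)f^2j_1(u)$. It produces the cross term of $Q$, because $2(t-\zeta)f^2=-(\vartheta f^2)'$ and
\[
\partial_tj_1(u)=\partial_1\Im(\bar u\partial_tu)-2\Im(\overline{D_1u}\,\partial_tu).
\]

\begin{lemma}\label{lem:limit}
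For square cells in the physical coordinates, with side tending to infinity, $\mathsf E_\Lambda(\beta)\to\mathsf E(\beta)$. Moreover $E(\lambda,\nu)=\mathsf E(\tan\nu)+O(\nu^2)$.
\end{lemma}

\begin{proof}
A function vanishing on the lateral boundary of a square extends periodically from any larger square with quantized flux. Conversely, cutting off a periodic minimizer on a square of side $2\ell$ changes its energy by $O(\ell)$. So $\mathsf E(\beta)$ is the large volume limit for both boundary conditions.

Writing the dependence on $\lambda$ explicitly, a dilation gives
\[
E(\lambda,\nu)=\sqrt{\cos\nu}\;\mathsf E(\tan\nu;\lambda/\cos\nu).
\]
The function $\lambda\mapsto\mathsf E(\beta;\lambda)$ is concave, and by~\eqref{eq:split} it lies between $E_0(\lambda)$ and $0$. It is therefore locally Lipschitz, uniformly in $\beta$.
\end{proof}

We call $u$ \emph{admissible} if it is locally Lipschitz and $f(|u|+|Du|+|\partial_tu|)$ decays exponentially in $t$. We call it \emph{controlled} if in addition $|fu|\le C$ and $\int f^2|u|^2dt\le C$. By~\eqref{eq:decay}, minimizers are controlled and satisfy $e\le C$. Define
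\[
v(x)=\int_0^1u(x,t)\,dt,\qquad\bj=\frac{j(v)}{\max(|v|,1/2)^2}.
\]

\begin{lemma}\label{lem:point}
There is $c_0>0$ such that, for controlled $u$ and $|\xi|,|\xi'|\le c_0$,
\begin{gather}
|Dv|^2+(1-|v|^2)^2+\int f^2|u-v|^2dt+\Bigl(\int f^2\bigl||u|^2-1\bigr|dt\Bigr)^2\le Ce,\label{eq:p1}\\
\bigl|\cR_\xi^{1/2}-\cR_{\xi'}^{1/2}\bigr|\le C|\xi-\xi'|,\qquad e\le C(\cR_\xi+|\xi|^2),\label{eq:p2}\\
\bigl|e-s|\xi|^2\bigr|\le C\bigl(\cR_\xi+|\xi|\cR_\xi^{1/2}+|\xi|^3\bigr),\label{eq:p3}\\
\cR_\xi\ge c\ \text{ where }|v|\le3/4,\qquad|\bj-\xi|^2\le C\cR_\xi .\label{eq:p4}
\end{gather}
\end{lemma}

\begin{proof}
Estimate~\eqref{eq:p1} follows from the lower bound on $Q$ and from~\eqref{eq:hardy}. Since $\Pi_\xi$ is linear in $\xi$, $\|\Pi_\xi\|\le C|\xi|$ and $\cR_0=e$, we get~\eqref{eq:p2}. If $|u|=1$, then $\|\Pi_\xi\|^2=s|\xi|^2$ by the definition of $s_1$ and $s_2$. In general~\eqref{eq:p1} gives
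\begin{equation}\label{eq:Pixi}
\|\Pi_\xi\|^2=s|\xi|^2+O(|\xi|^2e^{1/2}).
\end{equation}
The triangle inequality now gives~\eqref{eq:p3}. The first part of~\eqref{eq:p4} follows from~\eqref{eq:p1} and~\eqref{eq:p2} for small $c_0$. It implies the second part where $|v|\le1/2$. Elsewhere, use $\bj-\xi=|v|^{-2}\Im(\bar v(Dv-i\xi v))$ and $|Dv-i\xi v|^2\le C\cR_\xi$.
\end{proof}

\subsection{A duality-type result}
The next inequality reduces the problem to the plane. Its errors depend only on the test field $\xi$.

\begin{proposition}\label{prop:dual}
Let $u$ be periodic and controlled. Let $\xi\in H^1(\T;\R^2)$ vanish outside a set $F$ and satisfy $|\xi|\le c_0$. Then, for $c_0$ small enough,
\[
\int_Fe\ge\frac12\int_F\cR_\xi+s\int_\T\bigl(2\xi\cdot\bj-|\xi|^2\bigr)-C\int_\T\bigl(|\xi|^3+|\nabla\xi|^2\bigr).
\]
\end{proposition}

\begin{proof}
We have $e=\cR_\xi+2\Re\langle\Pi,\Pi_\xi\rangle-\|\Pi_\xi\|^2$, and
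\[
2\Re\langle\Pi,\Pi_\xi\rangle=2\sum_{i=1}^2\xi_i\int m_ij_i(u)\,dt+\frac{\xi_1}\alpha\int f^2(\eta_0'+\vartheta)\partial_t|u|^2+2\lambda f^4\eta_0(|u|^2-1)\,dt .
\]
The last integral vanishes by~\eqref{eq:eta}. Next,
\[
j(u)-j(v)=\nabla\Im(\bar vu)+\Im\bigl(\overline{(u-v)}\,(Du+Dv)\bigr),
\]
and $|j(v)-\bj|\le C|1-|v|^2|\,|Dv|$. By Lemma~\ref{lem:m} and~\eqref{eq:p1}, it follows that
\[
\int m_ij_i(u)\,dt=s\,\bj_i+\partial_iV_i+O(e),\qquad V_i=\int m_i\Im(\bar vu)\,dt .
\]
The function $z=\Im(\bar vu)$ has mean zero on $[0,1]$ and satisfies
\[
\partial_tz=\Im\bigl(\bar v(\partial_tu-\xi_1\eta'u)\bigr)+\xi_1\eta'z .
\]
So~\eqref{eq:hardy} gives $\int f^2z^2\le C\cR_\xi+C|\xi|^2\int f^2z^2$, and hence $|V_i|\le C\cR_\xi^{1/2}$. Using~\eqref{eq:Pixi} and~\eqref{eq:p2}, we arrive at
\[
e=\cR_\xi+s(2\xi\cdot\bj-|\xi|^2)+2\sum_i\xi_i\partial_iV_i+O\bigl(|\xi|\cR_\xi+|\xi|^3\bigr).
\]
Integrate over $F$, move the derivatives from $V_i$ to $\xi_i$, and apply Young's inequality.
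\end{proof}

\subsection{The core energy and the upper bound}
Let $\theta$ be the polar angle, and let $U=e^{i\theta}(1+\eta\,\partial_1\theta)$. We write $e^0$ for $e$ computed with $\mathcal A=0$. Define
\[
\Gamma(\sigma)=\inf\Bigl\{\int_{B_\sigma}e^0\,dx:\ u\text{ admissible},\ u=U\text{ for }|x|=\sigma\Bigr\}.
\]
Suppose that $u=e^{i\phi}(1+k_1\eta)$, where $k=\nabla\phi-\mathcal A$, $|k|\le C/|x|$ and $|\nabla k|\le C/|x|^2$. Then $\cR_k=O(|x|^{-4})$ for large $|x|$, and~\eqref{eq:p3} gives
\begin{equation}\label{eq:far}
e=s|k|^2+O(|x|^{-3}).
\end{equation}
Extending by $U$, we get $\Gamma(\sigma')\le\Gamma(\sigma)+2\pi s\log(\sigma'/\sigma)+C/\sigma$ for $\sigma'>\sigma$. So the limit
\begin{equation}\label{eq:gamma}
\gamma=\lim_{\sigma\to\infty}\bigl(\Gamma(\sigma)-2\pi s\log\sigma\bigr)
\end{equation}
exists in $[-\infty,\infty)$. We will see that it is finite. Let $G$ solve $-\Delta G=2\pi(\delta_0-1)$ on $\R^2/\Lambda_\triangle$, and put
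\begin{equation}\label{eq:W}
W_\triangle=\lim_{r\to0}\Bigl(\int_{(\R^2/\Lambda_\triangle)\setminus B_r}|\nabla G|^2+2\pi\log r\Bigr).
\end{equation}

\begin{proposition}\label{prop:upper}
For $\Lambda=R\Lambda_\triangle$, the minimizer satisfies
\[
\limsup_{\beta\to0}\Bigl(\int_\T e-2\pi s\log R\Bigr)\le\gamma+sW_\triangle .
\]
\end{proposition}

\begin{proof}
Let $k=-\nabla^\perp[G(\cdot/R)]$. The circulations of $k+\mathcal A$ lie in $2\pi\mathbb Z$, so there is a $\Lambda$-periodic function $e^{i\phi}$ on $\R^2\setminus\Lambda$ with $\nabla\phi=k+\mathcal A$.

Fix a large $\sigma$, and let $u_\sigma$ be a competitor for $\Gamma(\sigma)$, extended by $U$. Let $\chi$ vanish on $B_\sigma$ and equal one near $\partial B_{2\sigma}$. Take
\[
u=e^{i(\phi-\theta)}u_\sigma+\chi e^{i\phi}(k_1-\partial_1\theta)\eta\quad\text{in }B_{2\sigma},\qquad u=e^{i\phi}(1+k_1\eta)\quad\text{elsewhere}.
\]
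As $R\to\infty$, $k-\nabla\theta\to0$ in $C^1(B_{2\sigma})$. So~\eqref{eq:far} gives
\[
\int_\T e=\int_{B_\sigma}e^0(u_\sigma)+2\pi s\log(R/\sigma)+sW_\triangle+O(1/\sigma)+o(1).
\]
Optimize over $u_\sigma$ and let $\sigma\to\infty$.
\end{proof}

\section{The analysis of the vortices}\label{sec:vort}

\subsection{Starting point}
In this section $\Lambda$ has no non-zero vector shorter than $R/2$, $\psi=fu$ is a $\Lambda$-periodic minimizer, and $R\to\infty$. All estimates are uniform in $\Lambda$. Define the vorticity $\mu$ and the bad set $Z$ by
\[
2\pi\mu=\curl\bj+\beta,\qquad Z=\{|v|\le1/2\}.
\]
Since $|Dv|\le C$, we have $|\mu|\le C\one_Z$. Also $\mu(\T)=N$. If $V$ is a bounded open set whose boundary avoids $Z$, then $\mu(V)$ is the degree of $v$ on $V$, and so it is an integer. Let $\mathcal B$ be a maximal $1$-separated subset of $Z\subset\T$, and let $n=\#\mathcal B$. Then $|\mu|(\T)\le Cn$.

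We now recall the decomposition into discs. On $\T\times\R^+$ put $d\mathfrak m=2r^{-3}dy\,dr$, and let $\bar d(r)=\pi r^2/R^2$. The Bessel identity $(J_0^2+J_1^2)'(z)=-2J_1(z)^2/z$ gives
\begin{equation}\label{eq:bessel}
2\int_0^\delta|\widehat{\one_{B_r}}(p)|^2\frac{dr}{r^3}=\frac{4\pi^2}{|p|^2}\bigl(1-J_0^2-J_1^2\bigr)(\delta|p|).
\end{equation}
Take $\delta=\infty$ and use Parseval's formula. If $j$ is a periodic field with $\curl j=2\pi m-\beta$, we obtain
\begin{equation}\label{eq:FL}
\int_\T|j|^2\ge\int\bigl(m(B_r(y))-\bar d\,\bigr)^2\dm,
\end{equation}
with equality if $j$ is the rotated gradient of a periodic function. Dually, for a function $w(y,r)$ put
\[
\xi[w]=-\frac1\pi\nabla^\perp\int_0^\infty\one_{B_r}*w(\cdot,r)\,\frac{dr}{r^3}.
\]
Then
\begin{equation}\label{eq:FLdual}
\|\xi[w]\|_2^2\le\int w^2\dm,\qquad\int_\T\xi[w]\cdot\bj=\int w\,\bigl(\mu(B_r(y))-\bar d\,\bigr)\dm .
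\end{equation}
The first inequality also holds on $\R^2$. There, the choice $w=\one_{\{|y-a|<r\}}$ gives $\xi[w]=\nabla\theta_a$, where $\theta_a$ is the polar angle at $a$. If $|w|\le1$ and $w=0$ for $r<r_0$, then $|\xi[w]|\le C/r_0$.

Let $\varrho\ge0$ be smooth and radial, supported in $B_1$, with integral one, and let $\varrho_\ell=\ell^{-2}\varrho(\cdot/\ell)$. Put
\[
d(y,r)=(\varrho_{\sqrt r}*\mu)(B_r(y)),\qquad S=\dist(d,\{0,1\}).
\]
For constants $M_0$ and $\delta_0\le1/10$, let $w$ be the indicator function of the set $\{d>1/2,\ M_0\le r\le\delta_0R\}$. Let $\tilde w(\cdot,r)=\varrho_{\sqrt r}*w(\cdot,r)$ and $\xi_0=\xi[\tilde w]$.

\begin{proposition}\label{prop:apriori}
One can fix $M_0$ and $\delta_0$ so that
\[
\int_\T e\ge N(2\pi s\log R-C)+c\Bigl(n+\int_\T\cR_{\xi_0}+\int_{M_0\le r\le\delta_0R}S\dm\Bigr).
\]
\end{proposition}

\begin{proof}
For each $r$, the support of $w(\cdot,r)$ has measure at most $Cnr^2$. Write $\xi_0=\int\xi_r\,dr/r$. Young's inequality gives
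\[
\|\xi_r\|_\infty\le C/r,\qquad\|\xi_r\|_3^3+\|\nabla\xi_r\|_2^2\le Cn/r .
\]
So the part $\xi_{\ge M}$ of $\xi_0$ coming from $r\ge M$ satisfies
\begin{equation}\label{eq:xiM}
\|\xi_{\ge M}\|_\infty\le C/M,\qquad\|\xi_{\ge M}\|_3^3+\|\nabla\xi_{\ge M}\|_2^2\le Cn/M .
\end{equation}
For $M_0\le r\le\delta_0R$ we have
\[
2wd-w^2-d=|d-\tfrac12|-\tfrac12\ge S-\one_{\{d\notin\mathbb Z\}} .
\]
The number $d(y,r)$ is an integer unless $\partial B_r(y)$ passes within $\sqrt r+1$ of $\mathcal B$. Such $y$ have measure at most $Cnr^{3/2}$. Also $\int d\,dy=\pi r^2N$ and $\int w\bar d\dm\le Cn\delta_0^2$. So~\eqref{eq:FLdual} gives
\[
\int_\T2\xi_0\cdot\bj-|\xi_0|^2\ge2\pi N\log\frac{\delta_0R}{M_0}+\int_{M_0\le r\le\delta_0R}S\dm-Cn\bigl(M_0^{-1/2}+\delta_0^2\bigr).
\]
Insert this and~\eqref{eq:xiM} in Proposition~\ref{prop:dual}. By~\eqref{eq:p4} and the Lipschitz bound on $|v|$, we have $n\le C\int\cR_{\xi_0}$, with $C$ independent of large $M_0$. The errors are therefore absorbed when $M_0$ is large and $\delta_0$ is small.
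\end{proof}

Propositions~\ref{prop:upper} and~\ref{prop:apriori} show that $\gamma$ is finite. From now on we assume
\begin{equation}\label{eq:H}
\int_\T e\le N(2\pi s\log R+C).
\end{equation}
It follows that
\begin{equation}\label{eq:apriori}
n+\int_\T\cR_{\xi_0}+\int_{M_0\le r\le\delta_0R}S\dm\le CN .
\end{equation}

\subsection{Selection of the vortices}
Let $L=\lfloor\log\log R\rfloor$. For a finite set $X$ we write $\mu_X=\sum_{a\in X}\delta_a$.

\begin{proposition}\label{prop:select}
There are $\sigma\in[L^3,L^{3L}]$ and sets $Y\subset X\subset\mathcal B$ with the following properties.
\begin{itemize}
\item[(i)] The set $X$ is $L\sigma$-separated. For $a\in X$ we have $Z\cap B_{L\sigma/2}(a)\subset B_{2\sigma/L}(a)$, $\mu(B_\sigma(a))=1$, and
\begin{equation}\label{eq:ann}
\int_{\sigma/4\le|x-a|\le3\sigma}\cR_{\nabla\theta_a}\le CL^{-1/2}.
\end{equation}
\item[(ii)] If $|\varphi|\le1$ and $|\nabla\varphi|\le R^{-1/2}$, then $\bigl|\int\varphi\,d(\mu-\mu_X)\bigr|\le CNL^{-1/2}$. In particular $|\#X-N|\le CNL^{-1/2}$.
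\item[(iii)] The set $Y$ is $(R/\log L)$-separated, and $\#Y=(1+o(1))N$.
\end{itemize}
\end{proposition}

Note that $\sigma=R^{o(1)}$.

\begin{proof}
\emph{Choice of scale.} Let $\sigma_i=L^{3i}$ and $\mathcal N_0=\mathcal B$. Let $\mathcal N_i$ be a maximal $(\sigma_i/L)$-separated subset of $\mathcal N_{i-1}$. Every point of $Z$ is within $2\sigma_i/L$ of $\mathcal N_i$. By~\eqref{eq:apriori} there is $i\in\{1,\dots,L\}$ such that, with $\sigma=\sigma_i$,
\begin{equation}\label{eq:pigeon}
\#(\mathcal N_i\setminus\mathcal N_{i+1})+\int_{\sigma\le r\le2\sigma}S\dm+\int_{\sigma/8\le\dist(x,Z)\le4\sigma}\cR_{\xi_0}\le\frac{CN}L .
\end{equation}
Choose $r_*\in[\sigma,2\sigma]$ with $\int S(y,r_*)\,dy\le CNr_*^2/L$.

Call $a\in\mathcal N_i$ isolated if no other point of $\mathcal N_i$ is within $L\sigma$ of it. Its degree is then the integer $\mu(B_\sigma(a))$. Let $X$ consist of the isolated points of degree one for which the integral of $\cR_{\xi_0}$ over the annulus in~\eqref{eq:ann} is at most $L^{-1/2}$. Call a point of $\mathcal N_i$ exceptional if it is neither in $X$ nor isolated of degree zero.

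There are at most $CNL^{-1/2}$ exceptional points. Indeed, $\mathcal N_{i+1}$ is $L^2\sigma$-separated, so at most $2\#(\mathcal N_i\setminus\mathcal N_{i+1})$ points are not isolated. An isolated point of degree other than $0$ or $1$ contributes at least $r_*^2$ to $\int S(y,r_*)\,dy$. The remaining exceptional points are counted by the last term in~\eqref{eq:pigeon}.

\emph{Proof of} (i). By~\eqref{eq:p2}, it is enough to show that $\|\xi_0-\nabla\theta_a\|_2^2\le C/L$ on the annulus. The value $\xi[\tilde w](x)$ involves only $\tilde w(y,r)$ with $|y-x|\le r$, and we compare $\tilde w$ with $\one_{\{|y-a|<r\}}$ for such $(y,r)$.

Radii $r<\sigma/16$ contribute to neither field. Radii $r>\sqrt L\sigma$ contribute $O(1/(\sqrt L\sigma))$ pointwise to both. In between, the two functions agree unless $\bigl||y-a|-r\bigr|\le2\sqrt r+2\sigma/L$. That set has $\mathfrak m$-measure at most $C(\sigma^{-1/2}+L^{-1})$, and~\eqref{eq:FLdual} gives the claim.

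\emph{Proof of} (ii). We have $d(y,r_*)=\mu_X(B_{r_*}(y))$, unless $B_{2r_*}(y)$ contains an exceptional point or $\partial B_{r_*}(y)$ passes within $\sqrt{r_*}+2\sigma/L$ of $\mathcal N_i$. These $y$ have measure at most $CNr_*^2L^{-1/2}$. For all $y$ the two numbers differ by at most $S+2$. Hence
\[
\int\bigl|d(y,r_*)-\mu_X(B_{r_*}(y))\bigr|\,dy\le CNr_*^2L^{-1/2}.
\]
Now integrate the difference against $\varphi(y)/(\pi r_*^2)$. The averaging of $\varphi$ costs only $O(N\sigma R^{-1/2})$.

\emph{Proof of} (iii). Let $N'$ be the number of points of $X$ within $R/\log L$ of another point of $X$. Let $Y$ be the rest of $X$. Suppose that $2R/\log L\le r\le\delta_0R$. Apply (ii) to the averages over $B_r$ of functions bounded by one. This gives
\[
\int\bigl|d(y,r)-\mu_X(B_r(y))\bigr|\,dy\le CNr^2L^{-1/2}.
\]
Therefore
\[
cN'r^2\le\int\bigl(\mu_X(B_r(y))-1\bigr)_+dy\le\int S(y,r)\,dy+CNr^2L^{-1/2}.
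\]
Integrating against $dr/r^3$ and using~\eqref{eq:apriori}, we get $N'\log\log L\le CN$.
\end{proof}

\subsection{The energy near and away from the vortices}

\begin{lemma}\label{lem:core}
Uniformly in $a\in X$, we have $\int_{B_\sigma(a)}e\ge2\pi s\log\sigma+\gamma-o(1)$.
\end{lemma}

\begin{proof}
After a magnetic translation we may take $a=0$. Since $e\le C$ and $\beta\sigma^3\to0$ faster than any power of $1/L$, replacing $D$ by $\nabla$ in $B_\sigma$ causes negligible errors. We make this replacement.

Let $k=\nabla\theta$ and $\mathcal O=\{\sigma/2\le|x|\le\sigma\}$. On $\mathcal O$ write $v=|v|e^{i(\theta+\varphi)}$. After multiplying $u$ by a constant phase, $\varphi$ has mean zero on $\mathcal O$. By~\eqref{eq:p4}, \eqref{eq:ann} and Poincar\'e's inequality,
\begin{equation}\label{eq:phase}
\int_{\mathcal O}|\nabla\varphi|^2+\sigma^{-2}\varphi^2\le CL^{-1/2}.
\end{equation}
Write $u=e^{i(\theta+\varphi)}\tilde u$ and $\tilde u=1+k_1\eta+z$. By~\eqref{eq:p1}, $\int f^2|\tilde u-1|^2dt\le Ce$. The mean of $z$ over $[0,1]$ is real, and
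\begin{align*}
2\Re z&=(|u|^2-1-2k_1\eta)-|\tilde u-1|^2,\\
\partial_tz&=(\partial_t\tilde u-k_1\eta'\tilde u)+k_1\eta'(\tilde u-1).
\end{align*}
So~\eqref{eq:hardy}, \eqref{eq:p2} and the bound $e\le C$ give
\begin{equation}\label{eq:z}
\int f^2|z|^2dt\le C(\cR_k+\sigma^{-4}).
\end{equation}

Let $\chi$ equal one near $|x|=\sigma/2$ and zero near $|x|=\sigma$, with $0\le\chi\le1$ and $|\nabla\chi|\le C/\sigma$. Put
\[
u'=e^{i(\theta+\chi\varphi)}(1+k_1\eta+\chi z)\quad\text{on }\mathcal O,\qquad u'=u\quad\text{on }B_{\sigma/2}.
\]
This is a controlled competitor for $\Gamma(\sigma)$. Up to a common phase, the $\mathbb C^3$-component of $\Pi-\Pi_k$ for $u'$ equals $\chi$ times that for $u$, plus an error bounded by
\[
C\bigl(|\nabla\varphi|+\sigma^{-1}|\varphi|\bigr)(1+t+|u|)+C\sigma^{-1}|z|+C\sigma^{-2}(1+t).
\]
The last component for $u'$ is
\[
\chi(|u|^2-1-2k_1\eta)+(1-\chi)k_1^2\eta^2-\chi(1-\chi)|z|^2 .
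\]
Since $|fz|\le C$, estimates~\eqref{eq:ann}, \eqref{eq:phase} and~\eqref{eq:z} give $\int_{\mathcal O}\cR_k(u')\le CL^{-1/2}$. By~\eqref{eq:p3}, the energies of $u$ and $u'$ on $\mathcal O$ both equal $2\pi s\log2+o(1)$. Hence $\int_{B_\sigma}e\ge\Gamma(\sigma)-o(1)$.
\end{proof}

Let $\mu'$ be obtained from $\mu$ by replacing its restriction to $B_\sigma(a)$ with $\delta_a$, for each $a\in X$. Put $\mu^\#=\varrho_L*\mu'$ and $c_\varrho=\int_{B_1}|\varrho*\nabla\theta|^2$.

\begin{lemma}\label{lem:outer}
There is a periodic field $j^\#$ with $\curl j^\#=2\pi\mu^\#-\beta$ such that
\[
\int_\T e\ge s\int_\T|j^\#|^2+N\bigl(\gamma+2\pi s\log L-sc_\varrho\bigr)-o(N).
\]
\end{lemma}

\begin{proof}
Let $\bar j=\varrho_L*\bj$. We first show that
\begin{equation}\label{eq:jbar}
\|\bar j\|_\infty\le CL^{-1/2},\qquad\|\bar j\|_3^3+\|\nabla\bar j\|_2^2=o(N).
\end{equation}
In the symmetric gauge centered at a point $x$, replace $u$ by $1$ on $B_L(x)$ and interpolate linearly on $B_{L+1}(x)\setminus B_L(x)$. Minimality and~\eqref{eq:decay} give $\int_{B_L(x)}e\le CL$. This proves the first bound.

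For the second, write $\bj=\xi_{\ge L}+g$. By~\eqref{eq:p4} and~\eqref{eq:apriori}, $\|\bj-\xi_0\|_2^2\le CN$. By~\eqref{eq:FLdual}, $\|\xi_0-\xi_{\ge L}\|_2^2\le CN\log L$. So $\|g\|_2^2\le CN\log L$. Also $\|\varrho_L*g\|_\infty\le CL^{-1/2}$. Therefore
\[
\|\varrho_L*g\|_3^3+\|\nabla\varrho_L*g\|_2^2\le CNL^{-1/2}\log L .
\]
Together with~\eqref{eq:xiM}, this proves~\eqref{eq:jbar}.

Let $F=\{\dist(x,X)\ge\sigma\}$, $F'=\{\dist(x,X)\ge\sigma+L\}$ and $\xi=\varrho_L*(\one_{F'}\bar j)$. Then $\xi$ vanishes outside $F$, and
\[
\int2\xi\cdot\bj-|\xi|^2\ge\int_{F'}|\bar j|^2,\qquad\|\xi\|_3^3=o(N).
\]
On each ring $\sigma\le|x-a|\le\sigma+2L$, the integral of $|\nabla\xi|^2$ is $O(L^{-2})$, by~\eqref{eq:p4} and~\eqref{eq:ann}. On the rest of $F$ we have $\nabla\xi=\varrho_L*\nabla\bar j$. So Proposition~\ref{prop:dual} gives
\begin{equation}\label{eq:ext}
\int_Fe\ge s\int_{F'}|\bar j|^2-o(N).
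\end{equation}

For $a\in X$, let $k_a=\nabla\theta_a-\frac\beta2(x-a)^\perp$. Then $\varrho_L*k_a=k_a$ for $|x-a|>L$. On the annulus in~\eqref{eq:ann}, the field $\bj-k_a$ is a gradient. So on $\sigma/2\le|x-a|\le2\sigma$ we can write $\bar j=k_a+\nabla\bar\varphi$, where $\bar\varphi$ has mean zero and $\|\nabla\bar\varphi\|_2^2\le CL^{-1/2}$.

Let $\chi$ vanish on $B_{\sigma/2}(a)$ and equal one outside $B_\sigma(a)$, with $|\nabla\chi|\le C/\sigma$. Put $j^\#=\varrho_L*k_a+\nabla(\chi\bar\varphi)$ on $B_{\sigma+L}(a)$, and $j^\#=\bar j$ on $F'$. This field has the required curl, and
\[
\int_{B_{\sigma+L}(a)}|j^\#|^2=2\pi\log(\sigma/L)+c_\varrho+o(1).
\]
Combine this with~\eqref{eq:ext} and Lemma~\ref{lem:core}, and use $|\#X-N|\log L=o(N)$.
\end{proof}

\subsection{Lower bound on the interaction}
Let
\[
\mathcal U(\tau)=\frac1N\sum_{a\in Y}\ \sum_{a'\ne a}e^{-|a-a'|^2/(4\tau R^2)},
\]
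where $a'$ runs over the periodic extension of $Y$.

\begin{lemma}\label{lem:coulomb}
There is an absolute constant $C_1$ with the following property. Fix $\delta\le1/10$ and $T>\tau_0:=C_1\delta^2$. Then
\[
\frac1N\int_\T|j^\#|^2\ge2\pi\log\frac RL+c_\varrho+W_\triangle+\pi\int_{\tau_0}^T(\mathcal U-\Theta)\frac{d\tau}\tau-\varepsilon(\delta,T)-o(1),
\]
where $\varepsilon(\delta,T)\to0$ as $\delta\to0$ and $T\to\infty$.
\end{lemma}

\begin{proof}
We use~\eqref{eq:FL} with $d^\#=\mu^\#(B_r(y))$, and split the integral at $r=\delta R$.

\emph{Small discs.} On the plane, let $I(\ell)=\int_{r\le\ell}\varrho(B_r(y))^2\dm$. Since $I'(\ell)=2\pi/\ell+O(\ell^{-2})$, we have $I(\ell)=2\pi\log\ell+c_1+O(1/\ell)$ for some constant $c_1$.

For $r\le L^2$ we keep only those $y$ within $2L^2$ of $X$. They contribute $\#X\cdot I(L)$ to $\int(d^\#)^2\dm$. For $L^2\le r\le\delta R$, the number $d^\#$ is an integer outside a set of $y$ of measure $CNrL$. We have $(d^\#)^2\ge d^\#$ at integers, and $(d^\#)^2\ge d^\#-1/4$ always. The mean of $d^\#$ over $y$ is $\bar d$. Hence
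\begin{equation}\label{eq:small}
\frac1N\int_{r\le\delta R}(d^\#-\bar d)^2\dm\ge2\pi\log\frac{\delta R}L+c_1-\pi^2\delta^2-o(1).
\end{equation}

\emph{Large discs.} Here we measure lengths in units of $R$, which leaves $\mathfrak m$ unchanged. Put
\[
h_\delta(x)=2\int_0^\delta|B_r(0)\cap B_r(x)|\frac{dr}{r^3},\qquad g_T(x)=\pi\int_0^Te^{-|x|^2/4\tau}\frac{d\tau}\tau,\qquad K=g_T-h_\delta .
\]
Near the origin, both $h_\delta$ and $g_T$ equal $-2\pi\log|x|$ plus a Lipschitz function. So $K$ is Lipschitz, with Gaussian decay, and $K=g_T$ for $|x|\ge2\delta$. The transform $\hat h_\delta$ is given by~\eqref{eq:bessel}, and $\hat g_T=4\pi^2|p|^{-2}(1-e^{-T|p|^2})$.

For $C_1$ large we have $g_{\tau_0}\ge h_\delta$; by scaling it is enough to check this for $\delta=1$ and $|x|\le2$. The Bessel identity also gives $(J_0^2+J_1^2)(z)\ge e^{-C_1z^2}$. Therefore
\[
K\ge g_T-g_{\tau_0}\ge0,\qquad0\le\hat K\le4\pi^2|p|^{-2}-\hat h_\delta .
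\]
Write $\langle m,m'\rangle=\int_\T(K*m)\,dm'$. Parseval's formula gives
\[
\int_{r\ge\delta}(d^\#-\bar d)^2\dm\ge\langle\mu^\#,\mu^\#\rangle-N\hat K(0).
\]
Since $\hat K\ge0$, we have $\langle\mu^\#,\mu^\#\rangle\ge2\langle\mu_Y,\mu^\#\rangle-\langle\mu_Y,\mu_Y\rangle$.

By the separation of $Y$, the function $K*\mu_Y$ and its gradient are bounded by $C_{\delta,T}(\log L)^2$. So Proposition~\ref{prop:select}(ii) allows us to replace $\mu^\#$ by $\mu_X$ in $\langle\mu_Y,\mu^\#\rangle$, at a cost $o(N)$. Since $K\ge0$, we may then replace $\mu_X$ by $\mu_Y$. This gives
\begin{equation}\label{eq:large}
\frac1N\int_{r\ge\delta}(d^\#-\bar d)^2\dm\ge K(0)-\hat K(0)+\pi\int_{\tau_0}^T\mathcal U\,\frac{d\tau}\tau-o(1).
\end{equation}

\emph{The constant.} Apply the equality case of~\eqref{eq:FL} to $-\varrho_\ell*\nabla^\perp G$ on $\R^2/\Lambda_\triangle$, and let $\ell\to0$. The left side is $2\pi\log(1/\ell)+c_\varrho+W_\triangle+o(1)$. Radii $r\le\delta$ contribute $I(\delta/\ell)-\pi^2\delta^2$. The contribution of $r\ge\delta$ tends to the sum of $4\pi^2|p|^{-2}-\hat h_\delta(p)$ over the non-zero vectors $p$ of the reciprocal lattice. Poisson summation for $K$ now gives
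\begin{multline*}
c_\varrho+W_\triangle=2\pi\log\delta+c_1-\pi^2\delta^2+K(0)-\hat K(0)\\
+\pi\int_0^T\Theta\,\frac{d\tau}\tau+\sum_{p\ne0}\frac{4\pi^2e^{-T|p|^2}}{|p|^2}.
\end{multline*}
Add~\eqref{eq:small} and~\eqref{eq:large}, and compare with this identity. The lemma follows, with $\varepsilon(\delta,T)$ equal to the last sum plus $\pi\int_0^{\tau_0}\Theta\,d\tau/\tau$.
\end{proof}

Lemmas~\ref{lem:outer} and~\ref{lem:coulomb} give, under assumption~\eqref{eq:H},
\begin{equation}\label{eq:final}
\frac1N\int_\T e\ge2\pi s\log R+\gamma+sW_\triangle+\pi s\int_{\tau_0}^T(\mathcal U-\Theta)\frac{d\tau}\tau-s\,\varepsilon(\delta,T)-o(1).
\end{equation}
Let $q=\#Y/N$, so that $q\to1$. Theorem~\ref{thm:UO} and a dilation give $\mathcal U(\tau)\ge q\,\Theta(q\tau)$. Hence
\begin{equation}\label{eq:UO}
\mathcal U\ge\Theta-o(1)\quad\text{locally uniformly on }(0,\infty).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
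For each $\beta$, Lemma~\ref{lem:limit} provides a large square cell with $\mathsf E_\Lambda(\beta)\le\mathsf E(\beta)+\beta^2$. By Proposition~\ref{prop:upper}, its minimizer satisfies~\eqref{eq:H}. Use~\eqref{eq:final} and~\eqref{eq:UO}, and let first $\beta\to0$ and then $\delta\to0$, $T\to\infty$. Since $R^{-2}=\beta/2\pi$, identity~\eqref{eq:split} gives
\[
\mathsf E(\beta)\ge E_0+\frac\beta{2\pi}\bigl(2\pi s\log R+\gamma+sW_\triangle\bigr)-o(\beta).
\]
Proposition~\ref{prop:upper} gives the matching upper bound for $\mathsf E_{R\Lambda_\triangle}(\beta)\ge\mathsf E(\beta)$. Finally, \eqref{eq:main} follows from Lemma~\ref{lem:limit}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The hypothesis implies~\eqref{eq:H}. Take $\sigma$ and $Y$ from Proposition~\ref{prop:select}.

For $a\in Y$, the function $v$ has degree one on $\partial B_\sigma(a)$, and $|v|>1/2$ there. By~\eqref{eq:p2} and~\eqref{eq:ann}, the integral of $e$ over any unit disc centered on this circle tends to zero. By~\eqref{eq:p1} and the Lipschitz bound from~\eqref{eq:decay}, $|u(\cdot,0)-v|\to0$ uniformly on the circle. This proves (i).

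By Theorem~\ref{thm:energy}, the left side of~\eqref{eq:final} is $2\pi s\log R+\gamma+sW_\triangle+o(1)$. The set $Y$ does not depend on $\delta$ and $T$. So~\eqref{eq:final} and~\eqref{eq:UO} show that $\int_J(\mathcal U-\Theta)\,d\tau/\tau\to0$ for each compact interval $J\subset(0,\infty)$. Since $\mathcal U$ is increasing and $\Theta$ is continuous, $\mathcal U(\tau)\to\Theta(\tau)$ for every $\tau$.

Let $\ell_\triangle=(2/\sqrt3)^{1/2}$ be the spacing of $\Lambda_\triangle$, and let $\ell<\ell_\triangle$. The fraction of points of $Y$ with a neighbor within $\ell R$ is at most $e^{\ell^2/4\tau}\Theta(\tau)+o(1)$. The first term tends to zero as $\tau\to0$. After deleting $o(N)$ points, which preserves (i), we may therefore assume that $R^{-1}Y$ is $(\ell_\triangle-o(1))$-separated.

We now use the following classical fact~\cite{FT}. In an $\ell$-separated subset of the plane, every Voronoi cell has area at least $\sqrt3\,\ell^2/2$, with equality only for a regular hexagon of inradius $\ell/2$ centered at its point.

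The Voronoi cells of $R^{-1}Y$ thus have area at least $1-o(1)$, and their mean area is $1+o(1)$. So all but $o(N)$ of them have area $1+o(1)$. By separation, for all but $o(N)$ points $a$ the same is true of every point of $R^{-1}(Y-a)$ in a disc about the origin whose radius tends slowly to infinity. Any local limit of the sets $R^{-1}(Y-a)$ along such points is $\ell_\triangle$-separated and contains the origin. All its Voronoi cells have area at most one, so they are regular hexagons. The limit is therefore a rotated copy of $\Lambda_\triangle$, and (ii) follows by compactness.
\end{proof}

\end{document}
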